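\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{fact}{Fact}
\newtheorem*{thkm}{Theorem KM}
\newtheorem*{thkmy}{Theorem KMY}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title{The Duffin--Schaeffer theorem on curved Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
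\maketitle

\begin{abstract}
Let $K\subset[0,1]$ be the Cantor set of numbers missing one digit in a sufficiently large base, and let $f$ be a non-constant analytic function whose local inverses are not polynomials, such as $f(y)=y^2$. We prove that the Duffin--Schaeffer theorem holds on $f(K)$, with an asymptotic count of the solutions, for every function $\psi:\N\to[0,1/2]$. Consequently, for every sequence of denominators and every $\psi$, the set of $\psi$-well approximable numbers has the same size for the natural measure on $f(K)$ as for Lebesgue measure. We also prove an inhomogeneous counting theorem for all denominators $q_n\gg n^{1+\ve}$, with no separation hypothesis, and the Duffin--Schaeffer theorem on $K$ itself when $\psi(q)\ll q^{-1+\tau_0}$ for an absolute constant $\tau_0>0$.
\end{abstract}

\parskip=1ex

\section{Introduction and results}

\subsection{Motivation and the main theorem}

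Let $\psi:\N\to[0,1/2]$ be an arbitrary function and let $\cA=(q_n)_{n\in\N}$ be an increasing sequence of natural numbers. Write $\|\cdot\|$ for the distance to the nearest integer, and consider the sets
\begin{align*}
W_{\cA}(\psi)&:=\{x\in\R:\ \|q_nx\|\le\psi(q_n)\text{ for infinitely many }n\},\\
W'(\psi)&:=\{x\in\R:\ |qx-a|\le\psi(q)\text{ for infinitely many coprime }a\in\Z,\ q\in\N\}.
\end{align*}
Both may be viewed as subsets of $\T:=\R/\Z$, where we denote Lebesgue measure by $|\cdot|$. Their Lebesgue measure is governed by the following theorem of Koukoulopoulos and Maynard \cite{KM}, conjectured by Duffin and Schaeffer in 1941. Here $\varphi$ is Euler's function.

\begin{thkm}
The measure $|W'(\psi)|$ is $0$ or $1$ according as $\sum_q\varphi(q)\psi(q)/q$ converges or diverges.
\end{thkm}

Suppose now that $x$ is confined to a fractal carrying a probability measure $\mu$. Unless the fractal has some arithmetic bias, one expects $\mu$ to give these sets the same size as Lebesgue measure does. Pollington, Velani, Zafeiropoulos and Zorin \cite{PVZZ} formulated this expectation as a counterpart of the `Dream Theorem' for manifolds. They confirmed it for certain rapidly growing sequences $\cA$, provided that the Fourier transform
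\[
\widehat\mu(t):=\int e(-tx)\dd\mu(x),\qquad e(x):=e^{2\pi ix},
\]
decays quickly enough. They also observed that Fourier decay alone cannot handle all sequences, since Kaufman's measures live on badly approximable numbers.

We show that on a family of explicit Cantor sets the expectation is correct for \emph{every} $\cA$ and \emph{every} $\psi$. Throughout, $\nu$ is a compactly supported probability measure on $\R$ such that
\begin{equation}\label{l1}
\int_{-T}^{T}|\widehat\nu(t)|\dd t\ll T^{\delta}\qquad(T\ge1)
\end{equation}
for a small $\delta>0$. In the terminology of Yu \cite{Yu}, its Fourier $\ell^1$ dimension is at least $1-\delta$. The basic example is the natural measure on the set $K$ of numbers in $[0,1]$ that miss one prescribed digit in base $b$. It satisfies \eqref{l1} once $b$ is large in terms of $\delta$; see Appendix~A.

We call $f$ \emph{curved} if it is real analytic and non-constant on an open interval containing the support of $\nu$, and no polynomial $p$ satisfies $p(f(y))=y$ identically. Every polynomial of degree at least two is curved. So are $e^y$ and, on $(-1,\infty)$, the function $1/(1+y)$. We study the image measure $\mu=f_*\nu$. Put
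\begin{align*}
R'(x,Q)&:=\#\{q\le Q:\ |qx-a|\le\psi(q)\text{ for some }a\text{ coprime to }q\},\\
\Lambda(Q)&:=2\sum_{q\le Q}\frac{\varphi(q)\psi(q)}{q}.
\end{align*}

\begin{thm}\label{main}
For every $\ve\in(0,1/2)$ there is $\delta>0$ with the following property. Let $\nu$ satisfy \eqref{l1}, let $f$ be curved and let $\mu=f_*\nu$. Then, for every $\psi:\N\to[0,1/2]$,
\begin{equation}\label{count}
R'(x,Q)=\Lambda(Q)+O\big((\Lambda(Q)+1)^{1/2+\ve}\big)
\end{equation}
for $\mu$-almost all $x$. The implied constant may depend on $x$.
\end{thm}

In the next two statements $\mu$ is as in Theorem~\ref{main} with $\ve=1/4$, so that $\delta$ is an absolute constant. The first is immediate.

\begin{cor}\label{DS}
For every $\psi:\N\to[0,1/2]$,
\[
\mu\big(W'(\psi)\big)=\begin{cases}0&\text{if }\ \sum_q\varphi(q)\psi(q)/q<\infty,\\[1ex]
1&\text{if }\ \sum_q\varphi(q)\psi(q)/q=\infty.\end{cases}
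\]
\end{cor}

\begin{cor}\label{catlin}
For every sequence $\cA$ and every $\psi:\N\to[0,1/2]$,
\[
\mu\big(W_{\cA}(\psi)\big)=|W_{\cA}(\psi)|.
\]
\end{cor}

To deduce the second, let $\psi^*(q):=q\max\{\psi(n)/n:\ n\in\cA,\ q\mid n\}$, with the value $0$ if there is no such $n$. Then $\psi^*\le1/2$, and reducing fractions to lowest terms shows that $W_{\cA}(\psi)$ and $W'(\psi^*)$ contain the same irrational numbers. As $\mu$ has no atoms (see \S\ref{loc}), it remains to apply Corollary~\ref{DS} and Theorem~KM to $\psi^*$.

\begin{rem}
For example, let $K$ miss one digit in a base $b$ exceeding an absolute constant. Then both corollaries hold on the Cantor set $\{y^2:y\in K\}$, which has dimension $\log(b-1)/\log b<1$.
\end{rem}

\begin{rem}
Hypotheses of both kinds are needed. Corollary~\ref{catlin} can fail for a missing-digit measure itself, however large the base. Corollary~\ref{DS} fails for every non-atomic measure whose support has upper box dimension less than $1/2$. See Appendix~B.
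\end{rem}

\subsubsection{Relation to earlier work}

For \emph{monotonic} $\psi$ and $\cA=\N$, Khintchine's theorem on fractals is now well understood. Following work of Khalil and L\"uthi \cite{KL}, Yu \cite{Yu}, and Datta and Jana \cite{DJ}, it was proved for self-similar measures by B\'enard, He and Zhang \cite{BHZ}, and for smooth images of these measures by Shao \cite{Shao}. Those results allow far more general measures than ours. However, they rely on averaging over all denominators in a range, and this is not possible for arbitrary $\psi$.

For \emph{restricted} denominators, \cite{PVZZ} treats lacunary sequences, and sequences with $\log q_n\gg n^{1/B}$ that satisfy a separation condition. This was developed by Tan and Zhou \cite{TZ} and by Pavlenkov and Zorin \cite{PZ}; the latter allow polynomial growth when it is balanced by sufficient Fourier decay. On missing-digit sets, Wyatt \cite{Wy} has convergence results for polynomial denominators, and Chow and Yu \cite{CYV} study denominators that are powers of an integer. We know of no earlier singular measure on the line for which the Duffin--Schaeffer criterion was proved for all $\psi:\N\to[0,1/2]$.

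We borrow three ideas. The use of \eqref{l1} to carry moment estimates from Lebesgue measure to a fractal is due to Yu \cite{Yu} and to Chow and Yu \cite{CY}. The Lebesgue variance bound that we carry over is that of Koukoulopoulos, Maynard and Yang \cite{KMY}, which builds on \cite{KM,ABH}; it gives \eqref{count} for Lebesgue measure. Finally, \S\ref{thinsec} adapts the amplification method of Duke, Friedlander and Iwaniec \cite{DFI} for Kloosterman fractions.

What is new is an estimate that is uniform in $\psi$. After the change of variable $f^{-1}$, and apart from some resonant terms, the square of the counting function has polynomial Fourier decay. The exponent does not depend on $\nu$, so it beats $\delta$ when $\delta$ is small.

\subsection{Beyond the homogeneous and curved setting}

Our next result concerns the inhomogeneous problem of \cite{PVZZ}. We allow the shift to vary. Given real numbers $\gamma_q$ $(q\in\N)$, put
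\begin{gather*}
R(x,N):=\#\{n\le N:\ \|q_nx-\gamma_{q_n}\|\le\psi(q_n)\},\qquad\Psi(N):=\sum_{n\le N}\psi(q_n),\\
E(N):=\sum_{m<n\le N}\gcd(q_m,q_n)\min\Big(\frac{\psi(q_m)}{q_m},\frac{\psi(q_n)}{q_n}\Big).
\end{gather*}

\begin{thm}\label{inhom}
For every $\ve\in(0,1/2)$ there is $\delta>0$ with the following property. Let $\nu$ satisfy \eqref{l1}, let $f$ be curved and let $\mu=f_*\nu$. Suppose that $q_n\gg n^{1+\ve}$. Then, for every $\psi:\N\to[0,1/2]$ and every choice of shifts,
\[
R(x,N)=2\Psi(N)+O\big((\Psi(N)+E(N)+1)^{1/2+\ve}\big)
\]
for $\mu$-almost all $x$.
\end{thm}

For these measures, this removes the separation condition from \cite[Theorem~4]{PVZZ} and lowers the required growth to almost linear. The logarithmic factor in the error term there becomes a small power. For instance, $q_n=n^2$ and $\psi(n^2)=1/n$ $(n\ge2)$ give $E(N)\ll\log N$. Hence, for each $\gamma\in\R$ and $\mu$-almost all $x$,
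\[
\#\{n\le N:\ \|n^2x-\gamma\|\le1/n\}\sim2\log N.
\]

Without curvature, some restriction on $\psi$ is unavoidable. The following theorem covers the range $\psi(q)\ll1/q$ of Erd\H{o}s \cite{Er} and Vaaler \cite{Va} with a power to spare. It applies to $K$ itself, and includes approximation with prime denominators in that range.

\begin{thm}\label{flat}
There is an absolute constant $\tau_0>0$ with the following property. For every $\ve\in(0,1/2)$ there is $\delta>0$ such that, if $\nu$ satisfies \eqref{l1} and $\psi:\N\to[0,1/2]$ satisfies $\psi(q)\ll q^{-1+\tau_0}$, then \eqref{count} holds for $\nu$-almost all $x$.
\end{thm}

\begin{rem}
The admissible values of $\delta$ are effective but very small. In particular, our results do not reach the middle-third Cantor set.
\end{rem}

\section{Basic estimates and the convergence case}

Fix $\ve$. Implied constants may depend on $\ve$, $\nu$, $f$ and the cutoff $\chi_0$ introduced below. \emph{Exponents} depend only on $\ve$ and on any parameters indicated, and $\delta$ is chosen last. We write $X^{o(1)}$ for a factor that is $O_\zeta(X^\zeta)$ for every $\zeta>0$. An integral with no measure displayed is a Lebesgue integral, over $\T$ unless stated otherwise.

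\subsection{Passing from Lebesgue measure to $\mu$}\label{loc}

By \eqref{l1} and Wiener's lemma, $\nu$ has no atoms. Hence neither does $\mu$. Let $k_0$ be a large integer depending only on $\ve$. Since $f$ is curved, no derivative of a local inverse of $f$ vanishes identically. So, for all but countably many $y$, there is a local inverse $\Theta$ sending $f(y)$ to $y$, and a closed interval $I_0$ of length less than $1$ centred at $f(y)$, such that
\[
\Theta^{(k)}(x)\ne0\qquad(x\in I_0,\ 1\le k\le k_0).
\]
A countable covering reduces Theorems~\ref{main} and~\ref{inhom} to the same statements for $\mu_0:=f_*(\chi_0\nu)$, where $\chi_0\ge0$ is smooth and supported in the interior of one such $\Theta(I_0)$. We regard $\mu_0$ as a measure on $\T$.

Let $\chi:=|\Theta'|\,(\chi_0\circ\Theta)$ on $I_0$, extended to a $1$-periodic function vanishing off $I_0+\Z$. Extend $\Theta$ from $I_0$ to a smooth $1$-periodic function, and define
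\[
F_t(x):=\chi(x)\,e(t\Theta(x))\qquad(t\in\R).
\]
Integration by parts shows that, for every bounded interval $I$,
\begin{equation}\label{parts}
\int_IF_t\ll\frac{1+|I|}{|t|}.
\end{equation}

\begin{lem}\label{transfer}
Let $V$ be a step function on $\T$, let $T\ge1$ and let $2\delta\le\kappa\le1$. If $|\int VF_t|\le B|t|^{-\kappa}$ for all $|t|\ge T$, then
\[
\int V\dd\mu_0\ll T^{\delta}\int|V|+BT^{-\kappa/2}.
\]
\end{lem}

\begin{proof}
Fourier inversion for $(V\circ f)\chi_0$ and the substitution $y=\Theta(x)$ give
\[
\int V\dd\mu_0=\int_\R\widehat\nu(t)\Big(\int VF_t\Big)\dd t.
\]
To justify this, mollify and pass to the limit, noting that $\nu$ has no atoms and that the integral over $t$ converges absolutely by \eqref{l1} and \eqref{parts}. Now split that integral at $|t|=T$ and use \eqref{l1}.
\end{proof}

\subsection{Sums over progressions}

Curvature enters through the next lemma. We use it for finitely many values of $A$, depending only on $\ve$, and we take $k_0\ge2A+2$ for all of them.

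Call a set $\mathcal S\subseteq\Z$ \emph{$N$-sifted} if it is obtained by removing, for each prime $p\mid N$, either at most two or all of the residue classes modulo $p$.

\begin{lem}\label{AP}
Given $A\ge1$ there is $c(A)>0$ such that the following holds. Let $0<\eta\le1$, $|t|\le\eta^{-A}$ and $y\in\R$. Let $I$ be a bounded interval and let $\mathcal S$ be an $N$-sifted set of density $\omega$. Then
\[
\eta\sum_{j\in\mathcal S,\ y+j\eta\in I}F_t(y+j\eta)=\omega\int_IF_t+O\big((1+|I|)N^{o(1)}\eta^{c(A)}\big).
\]
\end{lem}

\begin{proof}
First let $\mathcal S=\Z$. By periodicity we may assume that $I\subseteq I_0$. If $|t|\le\eta^{-1/2}$, the left side is a Riemann sum with error $O(\eta(1+|t|))$, which suffices.

If $|t|>\eta^{-1/2}$, the integral is $O(\eta^{1/2})$ by \eqref{parts}. Choose an integer $k$ with $2\le k\le A+2$ such that $\lambda:=|t|\eta^k$ lies in $(\eta^{3/2},\eta^{1/2}]$, and put $L=2^{k-1}$. Van der Corput's test \cite[Theorems~5.9, 5.11 and~5.13]{Ti} states that, if $|\Phi^{(k)}|\asymp\lambda$ on an interval of length at most $J$, where $J\ge1$, then the sum over this interval satisfies
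\[
\sum_je(\Phi(j))\ll J\lambda^{1/(2L-2)}+J^{1-2/L}\lambda^{-1/(2L-2)}.
\]
Take $\Phi(j)=t\Theta(y+j\eta)$ and $J=1/\eta$. After removing $\chi$ by partial summation, we find that the left side in the lemma is $O(\eta^{1/(4L-4)})$.

For general non-empty $\mathcal S$, inclusion--exclusion produces $N^{o(1)}$ sums over progressions of step $d\eta$, with $d\mid N$. If $d\le\eta^{-1/2}$, apply the case just proved with $2A$ in place of $A$. If $d>\eta^{-1/2}$, then both $\eta$ times the sum and its expected value $d^{-1}\int_IF_t$ are $O((1+|I|)\eta^{1/2})$.
\end{proof}

\subsection{Estimating $\mu_0(E_q)$}

We treat two settings together. In the \emph{reduced setting} of Theorem~\ref{main}, $\gamma_q=0$, a numerator $a$ is \emph{admissible} for $q$ if $\gcd(a,q)=1$, and $\rho_q:=\varphi(q)/q$. In the \emph{shifted setting} of Theorem~\ref{inhom}, every numerator is admissible and $\rho_q:=1$. In both, let $\Delta_q:=\psi(q)/q$ and
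\[
E_q:=\Big\{x\in\T:\ \Big|x-\frac{a+\gamma_q}{q}\Big|\le\Delta_q\text{ for some admissible }a\Big\},\qquad\lambda_q:=|E_q|=2\rho_q\psi(q).
\]
Note that $1/\rho_q\ll q^{o(1)}$.

\begin{lem}\label{first}
There is an absolute constant $\kappa_0\in(0,1)$ such that the following holds when $\delta\le\kappa_0/2$. If $\psi(q)\ge q^{-2}$, $|t|\ge1$ and $I\subseteq\T$ is an arc, then
\[
\int_{E_q\cap I}F_t\ll\lambda_q|t|^{-\kappa_0},\qquad\mu_0(E_q\cap I)\ll\lambda_q|I|^{1/16},\qquad\mu_0(I)\ll|I|^{1/16}.
\]
\end{lem}

\begin{proof}
We have $\lambda_q\ge q^{-3}$. If $|t|\ge q^8$, then \eqref{parts} bounds the integral by $O(q/|t|)=O(\lambda_q|t|^{-1/2})$. Otherwise write $x=(a+\gamma_q)/q+y$, sum over $a$ using Lemma~\ref{AP} with $\eta=1/q$, and integrate over $|y|\le\Delta_q$. The result is $O(\lambda_q(|t|^{-1}+q^{-c(8)+o(1)}))$. This proves the first bound.

Inclusion--exclusion gives $|E_q\cap I|\ll\lambda_q(|I|+q^{-1/2})$. If $|I|<q^{-4}$, then also $|E_q\cap I|\le|I|\le\lambda_q|I|^{1/4}$. So $|E_q\cap I|\ll\lambda_q|I|^{1/8}$ in all cases. The last two bounds follow from Lemma~\ref{transfer} with $T=|I|^{-1/(8\kappa_0)}$.
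\end{proof}

Enlarging $\psi(q)$ to $q^{-2}$ where necessary, we see that $\mu_0(E_q)\ll\lambda_q+q^{-2}$ for all $q$. The Borel--Cantelli lemma now gives the following.

\begin{fact}\label{delete}
Any set of denominators over which $\sum\lambda_q$ converges contributes a bounded amount to the counting function, for $\mu_0$-almost all $x$. Such a set may therefore be deleted.
\end{fact}

In particular, Theorems~\ref{main} and~\ref{inhom} hold when their main terms are bounded.

\section{Establishing Theorems \ref{main} and \ref{inhom} modulo two overlap estimates}

Let $\tau\in(0,1)$. We call a pair of distinct denominators $q,r$ \emph{thick} if
\[
M(q,r):=qr\max(\Delta_q,\Delta_r)\ge\max(q,r)^\tau.
\]
For such a pair, $E_q\cap E_r$ contains long progressions, and we can treat the pair on its own.

\begin{prop}\label{thick}
Given $\tau$, there are $\theta,\kappa_1>0$ such that the following holds in either setting. Let $q,r$ be a thick pair with $\psi(q)\ge q^{-2}$ and $\psi(r)\ge r^{-2}$, and let $|t|\ge1$. Then at least one of the following is true.
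\begin{itemize}
\item[\rm(i)] $\displaystyle\int_{E_q\cap E_r}F_t\ll\big(\lambda_q\lambda_r+|E_q\cap E_r|\big)|t|^{-\kappa_1}$.
\item[\rm(ii)] We have $|E_q\cap E_r|\ll\psi(q)\psi(r)$, and the pair is \emph{$t$-resonant}: there are $u,w\in\N$ with
\[
1\le|uq-wr|\le|t|^\theta,\qquad u\psi(q)\le|t|^{-100\theta},\qquad w\psi(r)\le|t|^{-100\theta}.
\]
\end{itemize}
\end{prop}

For other pairs, $E_q\cap E_r$ may consist of a bounded number of arcs, and cancellation has to come from summing over $q$ and $r$. Split a finite set $\cB$ of denominators into non-empty \emph{classes}
\[
\cC=\{q\in\cB:\ Q/2<q\le Q,\ \ \Delta/2<\Delta_q\le\Delta\},
\]
where $Q$ and $\Delta$ are integer powers of $2$. Call an ordered pair of classes $\cC,\cC'$ \emph{thin} if their parameters satisfy
\begin{equation}\label{thindef}
QQ'\max(\Delta,\Delta')\le8X^\tau,\qquad X:=\max(Q,Q').
\end{equation}
Let $\cT$ be the set of ordered pairs $q\ne r$ in $\cB$ whose classes form a thin pair. Every pair $q\ne r$ outside $\cT$ is thick.

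\begin{prop}\label{thin}
There are absolute constants $\tau\in(0,1/10)$ and $\kappa_2>0$ such that the following holds in the reduced setting. If $\psi(q)\ge q^{-1-\tau}$ for all $q\in\cB$, then
\[
\sum_{(q,r)\in\cT}\int_{E_q\cap E_r}F_t\ll\Big(1+\sum_{(q,r)\in\cT}|E_q\cap E_r|\Big)|t|^{-\kappa_2}\qquad(|t|\ge1).
\]
The same bound holds with $e(tx)$ in place of $F_t(x)$ when $t$ is a non-zero integer.
\end{prop}

These are proved in \S\ref{thicksec} and \S\ref{thinsec}. In what follows we write
\[
S=S_{\cB}:=\sum_{q\in\cB}\mathbf 1_{E_q},\qquad\Lambda=\Lambda_{\cB}:=\sum_{q\in\cB}\lambda_q.
\]

\subsection{From variance bounds to counting}

We need a small variant of the standard result \cite[Lemma~1.5]{Ha}, allowing an exceptional set.

\begin{lem}\label{GK}
Let $A_n\subseteq\T$ be Borel sets, let $0\le p_n\le\min(1,w_n)$, and suppose that $\Omega(N):=\sum_{n\le N}w_n\to\infty$. Suppose that for each $Y\ge2$ there is a set $Z$ with $\mu_0(Z)\ll1/Y$ such that
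\[
\int_{\T\setminus Z}\Big(\sum_{a<n\le b}(\mathbf 1_{A_n}-p_n)\Big)^2\dd\mu_0\ll Y^{\ve}\big(\Omega(b)-\Omega(a)+1\big)
\]
whenever $0\le a<b$ and $\Omega(b)\le Y$. Then, for $\mu_0$-almost all $x$,
\[
\sum_{n\le N}(\mathbf 1_{A_n}(x)-p_n)\ll_x(\Omega(N)+1)^{1/2+\ve}.
\]
\end{lem}

\begin{proof}
Let $N_0=0$ and $N_j=\max\{N\ge0:\Omega(N)\le j\}$ for $j\ge1$. Take $Y=2^k$, and add the squared deviations over all blocks $(N_{i2^s},N_{(i+1)2^s}]$ with $i,s\ge0$ and $(i+1)2^s\le Y$. The total has integral $O(kY^{1+\ve})$ off $Z$. By Markov's inequality and the Borel--Cantelli lemma, for almost all $x$ it is at most $k^3Y^{1+\ve}$ once $k$ is large.

Each range $(0,N_j]$ with $j\le Y$ is a disjoint union of at most $k+1$ blocks, so its deviation is $O(k^2Y^{(1+\ve)/2})$. Since $\sum_{N_j<n\le N_{j+1}}p_n\le2$, the result for general $N$ follows by monotonicity.
\end{proof}

\subsection{Proof of Theorem \ref{main} modulo Propositions \ref{thick} and \ref{thin}}\label{mainproof}

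The Lebesgue input is \cite[Theorem~2]{KMY}, applied to the restriction of $\psi$ to $\cB$.

\begin{thkmy}
In the reduced setting, for every $\zeta>0$ and every finite set $\cB$,
\[
\int(S-\Lambda)^2\le\Lambda+O_\zeta(\Lambda^{1+\zeta}).
\]
The implied constant depends only on $\zeta$.
\end{thkmy}

Take $\tau$ from Proposition~\ref{thin}. By Fact~\ref{delete} we may delete all $q$ with $\psi(q)<q^{-1-\tau}$, and assume that $\sum\lambda_q=\infty$. Let $Y\ge2$, let $\cB$ be a finite set of remaining denominators with $\Lambda\le Y$, and put
\[
\kappa:=\min(\kappa_0,\kappa_1,\kappa_2,\theta),\qquad\delta:=\ve\kappa/8,\qquad T:=Y^{4/\kappa}.
\]
Thus $T^\delta=Y^{\ve/2}$ and $T^{-\kappa/2}=Y^{-2}$. Define
\[
Z:=\bigcup_{D\ge1}\big\{x\in\T:\ \|Dx\|\le2\max(D,T^\theta)^{-100}\big\}.
\]
The set indexed by $D$ consists of $D$ arcs, and $\sum_DD\max(D,T^\theta)^{-6}\ll T^{-4\theta}\le Y^{-2}$. So Lemma~\ref{first} gives
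\begin{equation}\label{Zsmall}
|Z|+\mu_0(Z)\ll Y^{-2},\qquad\int_ZS\dd\mu_0\ll\Lambda Y^{-2}.
\end{equation}

Let $U$ be the sum of $\mathbf 1_{E_q\cap E_r}$ over the ordered pairs $q\ne r$ in $\cB$ that lie outside $\cT$ and are $t$-resonant for some $|t|\ge T$. For such a pair, every $x\in E_q\cap E_r$ satisfies
\[
\|(uq-wr)x\|\le u\psi(q)+w\psi(r)\le2|t|^{-100\theta},
\]
and so lies in $Z$. Hence $0\le U\le S^2\mathbf 1_Z$.

Put $V:=(S-\Lambda)^2-U$. By Theorem~KMY and \eqref{Zsmall},
\[
\int|V|\le3\int(S-\Lambda)^2+2\Lambda^2|Z|\ll Y^{\ve/2}(\Lambda+1).
\]
Now let $|t|\ge T$ and write $V=(S^2-U)-2\Lambda S+\Lambda^2$. In $S^2-U$, the pairs in $\cT$ are covered by Proposition~\ref{thin}, and the other off-diagonal pairs by Proposition~\ref{thick}(i). All remaining terms are covered by Lemma~\ref{first} and \eqref{parts}. Therefore
\[
\int VF_t\ll\Big(1+\Lambda^2+\int S^2\Big)|t|^{-\kappa}\ll Y^2|t|^{-\kappa}.
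\]
Lemma~\ref{transfer} yields $\int V\dd\mu_0\ll Y^\ve(\Lambda+1)$. Finally, $V=(S-\Lambda)^2$ off $Z$ and $V\ge-2\Lambda S$ on $Z$. Using \eqref{Zsmall} again,
\[
\int_{\T\setminus Z}(S-\Lambda)^2\dd\mu_0\le\int V\dd\mu_0+2\Lambda\int_ZS\dd\mu_0\ll Y^\ve(\Lambda+1).
\]
The theorem follows from Lemma~\ref{GK}, applied to the sets $E_q$ with $p_q=w_q=\lambda_q$.

\subsection{Proof of Theorem \ref{inhom} modulo Proposition \ref{thick}}

Take $\tau=\ve/(2+2\ve)$, so that $\sum q_n^{-1+\tau}<\infty$. By Fact~\ref{delete} we may delete all $q\in\cA$ with $\psi(q)<q^{-1+\tau}$, and assume that $\Psi(N)\to\infty$. Every remaining pair is thick. Define $\kappa,\delta,T$ as above, omitting $\kappa_2$.

For a finite set $\cB\subset\cA$, let
\[
\Gamma:=\sum_{q,r\in\cB}\gcd(q,r)\min(\Delta_q,\Delta_r).
\]
The differences between the centres of the arcs of $E_q$ and of $E_r$ form a progression of step $\gcd(q,r)/qr$, each term occurring $\gcd(q,r)$ times. This gives the standard estimate
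\[
|E_q\cap E_r|=\lambda_q\lambda_r+O\big(\gcd(q,r)\min(\Delta_q,\Delta_r)\big),
\]
and so $\int(S-\Lambda)^2\ll\Gamma$.

This time we count the resonant pairs. Given $|t|\ge1$ and $n\in\N$, let $\beta(n)$ be the sum of $\psi(q)$ over those $q\in\cB$ with $q\mid n$ and $n\Delta_q\le|t|^{-100\theta}$. Put $\beta(n)=0$ for $n\le0$. Then
\[
\sum_n\beta(n)^2\le\sum_{q,r\in\cB}\frac{\psi(q)\psi(r)\,|t|^{-100\theta}}{\operatorname{lcm}(q,r)\max(\Delta_q,\Delta_r)}=|t|^{-100\theta}\,\Gamma.
\]
By Cauchy--Schwarz, the sum of $\psi(q)\psi(r)$ over the $t$-resonant pairs is at most
\[
\sum_{1\le|D|\le|t|^\theta}\ \sum_n\beta(n)\beta(n+D)\le2|t|^{-99\theta}\,\Gamma.
\]
Proposition~\ref{thick} and Lemma~\ref{first} now give $\int(S-\Lambda)^2F_t\ll(\Lambda^2+\Gamma)|t|^{-\kappa}$. So, if $\Lambda+\Gamma\ll Y$, Lemma~\ref{transfer} gives
\[
\int(S-\Lambda)^2\dd\mu_0\ll Y^{\ve/2}\,\Gamma+1.
\]
Take $\Omega=2\Psi+E$. For $\cB=\{q_n:a<n\le b\}$ we have $\Lambda+\Gamma\ll\Omega(b)-\Omega(a)$. Lemma~\ref{GK} with $Z=\emptyset$ completes the proof.

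\section{Establishing Proposition \ref{thick}}\label{thicksec}

Put $X=\max(q,r)$, $M=M(q,r)$ and $\rho=\rho_q\rho_r$. By symmetry we may assume that $\Delta_r\le\Delta_q$. Then $M=r\psi(q)$ and $\Delta_rM=\psi(q)\psi(r)$. We may take $t$ positive, and also large, since (i) is trivial for bounded $t$.

If $t>X^{14}$, then (i) follows from \eqref{parts}, because $E_q\cap E_r$ consists of $O(X)$ arcs and $\lambda_q\lambda_r\ge X^{-6}$. So assume that $t\le X^{14}$.

Fix $y$ with $|y|\le\Delta_r$. To a point $(a,b)\in\Z^2$ attach the coordinates
\[
x=\frac{b+\gamma_r}{r}+y,\qquad z=x-\frac{a+\gamma_q}{q}.
\]
Call the point admissible if $a$ is admissible for $q$ and $b$ for $r$. For a function $F$ on $\T$, let $\Sigma(F)$ be the sum of $F(x)$ over the admissible points with $|z|\le\Delta_q$, taken modulo translation by the vector $(q,r)$. Integrating $\Sigma(F)$ over $y$ gives $\int_{E_q\cap E_r}F$. Thus (i) follows if, uniformly in $y$,
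\begin{equation}\label{goal}
\Sigma(F_t)\ll\big(\rho M+\Sigma(1)\big)\,t^{-\kappa_1}.
\end{equation}

\subsection{Summing along lines}

A \emph{direction} is a pair of coprime integers $u,w$ with $1\le u\le r$. Given a direction, put
\[
D:=uq-wr,\qquad\eta:=\frac ur,\qquad\sigma:=\frac{u\psi(q)}{|D|},
\]
with $\sigma=\infty$ if $D=0$. Partition $\Z^2$ into the lines $L_n=\{ua-wb=n\}$. Along $L_n$ the point $(a,b)$ moves in steps $(w,u)$, and $x$ moves in steps $\eta$. The admissible points of $L_n$ form a $qr$-sifted set, whose density we denote by $\omega(n)$. On $L_n$ we have
\begin{equation}\label{line}
Dx=n+\beta+uqz,\qquad\beta:=u\gamma_q-w\gamma_r-wry.
\end{equation}

Suppose that $D\ne0$. Translation by $(q,r)$ sends $L_n$ to $L_{n+D}$. By \eqref{line}, the condition $|z|\le\Delta_q$ says that $x$ lies in the interval $I_n$ with centre $(n+\beta)/D$ and radius $\sigma$. Hence
\begin{equation}\label{lines}
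\Sigma(F)=\sum_{n\bmod D}\ \sum_{\substack{(a,b)\in L_n\text{ admissible}\\x\in I_n}}F(x),\qquad\frac{|D|\sigma}{\eta}=M.
\end{equation}

\begin{lem}\label{density}
If $D\ne0$, then $\omega(n)$ depends only on $\gcd(n,D)$, its mean over $n\bmod D$ is $\rho$, and $\omega(n)\ll\rho|D|^{o(1)}$.
\end{lem}

\begin{proof}
Only the reduced setting needs an argument. Write $\omega(n)=\prod_{p\mid qr}\omega_p(n)$, where $\omega_p(n)$ is the proportion of points on the line $ua-wb=n$ in $\mathbb F_p^2$ that satisfy the coprimality conditions at $p$. These conditions are preserved by non-zero scalars, so $\omega_p(n)$ depends only on whether $p\mid n$. They are also preserved by translation by $(q,r)$, so $\omega_p$ is constant if $p\nmid D$.

The mean of $\omega_p$ is the factor of $\rho$ at $p$, which is at least $(1-1/p)^2$. The Chinese remainder theorem gives the mean of $\omega$, and we also get $\omega(n)\le\rho\,(|D|/\varphi(|D|))^2$.
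\end{proof}

\begin{lem}\label{direction}
Given $\zeta\in(0,1)$ there is $c_\zeta\in(0,1]$ such that every direction with $\eta\le X^{-\zeta}$ satisfies
\[
\Sigma(F_t)\ll\big(\rho M+\Sigma(1)\big)(1+\sigma^{-1})\,t^{-c_\zeta}.
\]
\end{lem}

\begin{proof}
We apply Lemma~\ref{AP} on each line, with $A=14/\zeta$. If $D\ne0$, then \eqref{parts}, \eqref{lines} and Lemma~\ref{density} give
\[
\Sigma(F_t)\ll M(1+\sigma^{-1})\big(\rho\,t^{-1}+X^{o(1)}\eta^{c(A)}\big).
\]
This suffices, since $1/\rho\ll X^{o(1)}$ and $t\le X^{14}$.

If $D=0$, each line is preserved by translation by $(q,r)$, and in one period $x$ goes once round $\T$. By \eqref{line}, the lines that contribute satisfy $|n+\beta|\le\eta M$, and each contributes $\omega(n)/\eta$ points. In the shifted setting there are exactly $\eta\Sigma(1)$ such lines. In the reduced setting $|\beta|\le\eta M$, and $L_0$ has no admissible point because $q\ne r$. So there are at most $4\eta M$ of them. In both settings
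\[
\Sigma(F_t)\ll\Sigma(1)\,t^{-1}+\big(M+\Sigma(1)\big)X^{o(1)}\eta^{c(A)},
\]
which again suffices.
\end{proof}

\subsection{Choosing the direction}

Put $\theta:=c_{\tau/2}/400$. By Dirichlet's theorem there is a direction with
\[
u\le r/\sqrt M,\qquad|D|\le\sqrt M.
\]
It does not depend on $y$, and it has $\eta\le X^{-\tau/2}$. The following four cases cover all possibilities.

\noindent\emph{Case 1: $\sigma\ge t^{-200\theta}$.} Here \eqref{goal} follows at once from Lemma~\ref{direction}.

\noindent\emph{Case 2: $|D|\ge X^{\theta\tau/4}$.} We change direction. Choose integers $u',w'$ with $uw'-u'w=\pm1$, and let $D'=u'q-w'r$. After adding a multiple of $(u,w)$ and changing sign if necessary, we have $|D'|\le|D|/2$ and $u'\ge0$. Now $uD'-u'D=\pm r$ and $u|D'|\le r/2$, so
\[
r/2\le u'|D|\le3r/2.
\]
The new direction therefore has $\eta'\le3/(2|D|)\le X^{-\theta\tau/8}$ and $\sigma'\ge M/D^2\ge1$. Lemma~\ref{direction} gives \eqref{goal}.

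\noindent\emph{Case 3: $\sigma<1$ and $t^\theta\le|D|<X^{\theta\tau/4}$.} Here the cancellation comes from the sum over the lines. Both $t$ and $|D|$ are at most $M^{1/4}$. The total variation of $F_t$ on $I_n$ is $O(t)$. By inclusion--exclusion and partial summation, the inner sum in \eqref{lines} equals
\[
\frac{\omega(n)}{\eta}\int_{I_n}F_t+O(tX^{o(1)}).
\]
The errors add up to $O(M^{1/2}X^{o(1)})=O(\rho M/t)$. Hence
\begin{equation}\label{case3}
\Sigma(F_t)\ll\frac{M}{|D|}\,\sup_{v\in\R}\Big|\sum_{n\bmod D}\omega(n)F_t\Big(v+\frac nD\Big)\Big|+\frac{\rho M}{t}.
\end{equation}
Group the fractions $n/D$ by their reduced denominator $d$. By Lemma~\ref{density}, $\omega$ is constant on each group. The sum of $F_t(v+n/D)$ over a group is
\[
\varphi(d)\int F_t+O(|D|^{1-c}),
\]
where $c>0$ depends only on $\theta$. This is trivial for $d<|D|^{1/2}$, and otherwise follows from Lemma~\ref{AP} with $A=2/\theta$. By Lemma~\ref{density} again, the sum in \eqref{case3} is $O(\rho|D|(t^{-1}+|D|^{-c/2}))$. As $|D|\ge t^\theta$, we obtain \eqref{goal}.

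\noindent\emph{Case 4: $\sigma<t^{-200\theta}$ and $1\le|D|<t^\theta$.} We show that (ii) holds. Since $|D|<r$, we have $w\ge0$. If $w=0$, then $u=1$, $D=q$ and $\sigma=\Delta_q\ge q^{-3}>t^{-3\theta}$, a contradiction. So $w\ge1$. Moreover $u\psi(q)=\sigma|D|\le t^{-199\theta}$, and
\[
w\psi(r)\le(uq+|D|)\Delta_q\le2|D|\,u\psi(q)\le t^{-100\theta}
\]
for large $t$. Thus the pair is $t$-resonant. Finally, \eqref{lines} gives $\Sigma(1)\le2M+|D|\le3M$, so $|E_q\cap E_r|\le6\psi(q)\psi(r)$. This proves Proposition~\ref{thick}.

\section{Establishing Proposition \ref{thin}}\label{thinsec}

A bar over an integer denotes its inverse to the relevant modulus. Thus in $\bar r/q$ we have $r\bar r\equiv1\pmod q$.

\subsection{Preliminaries on modular inverses}

The next lemma says that a smooth phase in $b$ is independent of the position of $\bar b$.

\begin{lem}\label{kloost}
Let $L\ge1$. Let $n$ be squarefree with $X/L\le n\le X$, and let $K\le L$ be a positive integer coprime to $n$. Let $\cI\subseteq[0,X]$ and $\cJ$ be finite progressions of integers with common difference $K$. Suppose that on $[0,X]$ the function $w$ and the real function $\Phi$ satisfy
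\[
|w|\le1,\qquad|w'|\le L/X,\qquad|\Phi'''|\le L/X.
\]
Then
\[
\sum_{\substack{b\in\cI,\ m\in\cJ\\bm\equiv-1\ (n)}}w(b)e(\Phi(b))=\frac{\#\cJ}{n}\sum_{\substack{b\in\cI\\\gcd(b,n)=1}}w(b)e(\Phi(b))+O(L^2X^{49/50}).
\]
\end{lem}

\begin{proof}
Detect the condition $m\equiv-\bar b$ with additive characters indexed by $v\bmod n$. The term $v=0$ is the main term. For the others,
\[
\frac1n\sum_{v\not\equiv0}\gcd(v,n)\Big|\sum_{m\in\cJ}e(vm/n)\Big|\le\frac1n\sum_{v\not\equiv0}\frac{\gcd(v,n)}{\|vK/n\|}\ll X^{o(1)}.
\]
Partial summation removes $w$ at the cost of a factor $O(L)$. So it is enough to show, for every progression $\cI$ as in the statement, that
\begin{equation}\label{Sv}
\mathfrak S:=\sum_{b\in\cI,\ \gcd(b,n)=1}e\big(\Phi(b)+v\bar b/n\big)\ll LX^{39/40}\gcd(v,n).
\end{equation}
Let $H=X^{1/10}$. Two applications of van der Corput's differencing inequality give
\[
|\mathfrak S|^4\ll X^4/H+X^3\max_{1\le h_1,h_2\le H}|\mathfrak S_{h_1,h_2}|,
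\]
where in $\mathfrak S_{h_1,h_2}$ the phase has been differenced with steps $Kh_1$ and $Kh_2$. The twice differenced $\Phi$ has total variation at most $L^3H^2$. Write $b\equiv Kz\pmod n$, with $z$ running through consecutive integers. The rest of the phase is
\[
\frac{v\bar K}{n}\big(\bar z-\overline{z+h_1}-\overline{z+h_2}+\overline{z+h_1+h_2}\big).
\]
Modulo a prime $p\mid n$ with $p\nmid vh_1h_2(h_1+h_2)$, this rational function has a simple pole at $z=0$. Weil's bound (see \cite{Bo}) states that the complete exponential sum modulo $p$ of a rational function of bounded degree with a simple pole is $O(\sqrt p)$. It still applies after a linear term is added. At the other primes we use the trivial bound. By completion, the Chinese remainder theorem and partial summation,
\[
\mathfrak S_{h_1,h_2}\ll L^3H^2\cdot LX^{1/2+o(1)}\big(H^3\gcd(v,n)\big)^{1/2}\ll L^4X^{9/10}\gcd(v,n)^{1/2}.
\]
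This proves \eqref{Sv}.
\end{proof}

\subsection{A bilinear estimate}

For additive characters $G$, a power saving in the sum below is due to Duke, Friedlander and Iwaniec \cite{DFI}. Step~1 of the proof uses their amplifier. Their theorem cannot simply be applied to the Fourier series of $F_t$: the coefficients have $\ell^1$ norm about $|t|^{1/2}$, and we need $|t|$ slightly larger than $X^2$.

\begin{lem}\label{bilinear}
There is an absolute constant $\varpi\in(0,1/100)$ such that the following holds for large $X$. Let $P=X^\varpi$, and let $\cP$ consist of at least half of the primes in $(P,2P]$. Let $G$ be a $1$-periodic function which is a convex combination of functions $w\,e(\Phi)$ on $\R$, with $\Phi$ real and
\[
|w|\le1,\qquad|w'|\le P,\qquad|\Phi'|,\ |\Phi'''|\le PX^2.
\]
Suppose that $\xi\ge1/P$ and that
\begin{equation}\label{avg}
\Big|\frac1\ell\sum_{j\bmod\ell}G\Big(z+\frac j\ell\Big)\Big|\le\xi\qquad(z\in\R,\ \ell\in\cP).
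\end{equation}
Then, for any complex numbers $\alpha_q,\beta_r$ of modulus at most $1$,
\[
B:=\sum_{\substack{q,r\le X\\\gcd(q,r)=1}}\alpha_q\beta_r\,G\Big(\frac{\bar r}{q}\Big)\ll\xi^{1/4}X^{2+o(1)}.
\]
\end{lem}

\begin{proof}
In this proof the exponents in $P^{O(1)}$ are absolute and do not depend on $\varpi$. Let $\cQ$ be the set of integers in $[X/P,X]$ whose powerful part is at most $P^2$. At a cost of $O(X^2/P)$ we may assume that $q\in\cQ$ and $X/P\le r\le X$.

\noindent\emph{Step 1: Amplification.} Let $C_r$ be the sum of $\alpha_qG(\bar r/q)$ over the $q\in\cQ$ coprime to $r$. Write $(\#\cP)C_r$ as a sum over pairs $(\ell,q)$ with $\ell\in\cP$, group the pairs by $\ell q\bmod r$, and apply Cauchy--Schwarz. This gives
\begin{equation}\label{B1}
|B|^2\le X\sum_r|C_r|^2\le\frac{X^2}{(\#\cP)^2}\,\Sigma_1,\qquad
\Sigma_1:=\sum\alpha_{q_1}\overline{\alpha_{q_2}}\,G\Big(\frac{\bar r}{q_1}\Big)\overline{G\Big(\frac{\bar r}{q_2}\Big)}.
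\end{equation}
The last sum is over $q_1,q_2\in\cQ$, $k,\ell\in\cP$ and $X/P\le r\le X$ such that $\gcd(r,q_1q_2)=1$ and $r\mid kq_1-\ell q_2$.

There are $O(PX^2)$ terms with $kq_1=\ell q_2$. Every other quadruple $(q_1,q_2,k,\ell)$ allows $X^{o(1)}$ values of $r$. Also, $q_1q_2$ has $O(1)$ prime factors in $\cP$. So, at a cost of $O(PX^{2+o(1)})$ in $\Sigma_1$, we may impose
\begin{equation}\label{conds}
k\ne\ell,\qquad\gcd(k\ell,q_1q_2)=1,\qquad s:=\gcd(q_1,q_2)\le P.
\end{equation}
Now apply Cauchy--Schwarz in $(q_1,q_2,k)$, and use positivity to extend $q_1$ from $\cQ$ to $[X/P,X]$. We obtain
\begin{equation}\label{B2}
\Sigma_1\ll PX^{2+o(1)}+(PX^2\Sigma_2)^{1/2},\qquad
\Sigma_2:=\sum G\Big(\frac{\bar r}{q_1}\Big)\overline{G\Big(\frac{\bar r}{q_2}\Big)}\ \overline{G\Big(\frac{\overline{r'}}{q_1}\Big)}\,G\Big(\frac{\overline{r'}}{q_2}\Big).
\end{equation}
Here the sum is over $q_1,q_2,k$ and two pairs $(\ell,r)$, $(\ell',r')$, each subject to the conditions above, including \eqref{conds}. It has $O(P^3X^{2+o(1)})$ terms. By \eqref{B1} and \eqref{B2}, it suffices to prove that
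\begin{equation}\label{B3}
\Sigma_2\ll\xi P^3X^{2+o(1)}.
\end{equation}

\noindent\emph{Step 2: Locating the four points.} Write $q_1=sm$ and $q_2=sn$, so that $m$ and $n$ are coprime and at least $X/P^2$. Then
\[
km-\ell n=dr,\qquad km-\ell'n=d'r',\qquad1\le|d|,|d'|\le2P^2.
\]
We discard the terms with $\ell\mid\ell'd'$. There are $O(P^2X^{2+o(1)})$ of them, since $q_1,q_2,k,\ell',r'$ leave only $O(1)$ choices of $\ell$. Note that $\ell\nmid d$, because $\ell\nmid km$.

Fix $n,s,k,\ell,\ell',d,d'$ occurring in a remaining term. There are $XP^{O(1)}$ choices, and only $m$ is left to vary. Put $K_1:=s|dd'|k\ell'$. The conditions on $m$ are that it lies in an interval, that $\gcd(m,\ell n)=1$, and that
\[
d\mid km-\ell n,\qquad d'\mid km-\ell'n,\qquad\gcd(rr',s)=\gcd(m,k\ell')=1.
\]
The displayed conditions depend only on $m\bmod K_1$. The coprimality of $rr'$ to $mn$ is automatic.

Define $a,b$ by $an-bm=1$ and $0\le b<n$. We claim that, modulo $1$,
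\begin{equation}\label{points}
\frac{\bar r}{q_1}\equiv\frac{i-da/m}{s\ell},\qquad\frac{\bar r}{q_2}\equiv\frac{j-db/n}{sk},
\end{equation}
where $i\bmod s\ell$ and $j\bmod sk$ are determined by
\begin{equation}\label{ij}
mi\equiv da\pmod\ell,\qquad nj\equiv db\pmod k,\qquad ri\equiv rj\equiv ka-\ell b\pmod s.
\end{equation}
Indeed, the integers $v_1=(mi-da)/\ell$ and $v_2=(nj-db)/k$ satisfy
\[
\ell v_1r=\ell+m(ri-ka+\ell b),\qquad kv_2r=k+n(rj-ka+\ell b).
\]
So they are inverses of $r$ modulo $sm$ and $sn$ respectively. The same formulae hold for $r'$, with $\ell',d',i',j'$.

Let $n_1$ be the product of the primes that divide $n$ exactly once and do not divide $K_1$. Put $n_0:=n/n_1$ and $K:=K_1n_0$. Since $q_2\in\cQ$, we have $n_0\le K_1P^2$, so $K\le P^{O(1)}$. The integers $K,\ell,n_1$ are pairwise coprime.

We regard the sum as one over pairs $(b,m)$, and fix the classes of $b\bmod K\ell$ and $m\bmod K$, subject to the conditions above and to $bm\equiv-1\pmod{n_0}$. As $an_1=(1+bm)/n_0$, this fixes $a\bmod K_1$. By \eqref{ij} it fixes $j$, $i'$, $j'$ and $i\bmod s$. The only arithmetic conditions left are $\ell\nmid m$ and $bm\equiv-1\pmod{n_1}$. Finally,
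\begin{equation}\label{moves}
i\equiv d\bar n(b+\bar m)\pmod\ell.
\end{equation}
So, as $m$ runs over the non-zero classes modulo $\ell$, the residue $i$ runs over all classes modulo $\ell$ but one.

\noindent\emph{Step 3: Averaging over $m$ modulo $\ell$.} Cut the range of $m$ into $O(P^{10})$ intervals $J$ of length at most $X/P^{10}$. In \eqref{points} and its analogue for $r'$, write $a/m=b/n+1/(mn)$. On $J$, the quantity $1/(mn)$ varies by at most $P^{-4}X^{-2}$. Since $G'\ll PX^2$ and $|d|/\ell,\,|d'|/\ell'\le2P$, we may replace it by a constant on $J$, with an error $O(1/P)$ in each term.

We call the set of terms with a given choice of all the fixed data and of $J$ a \emph{cell}. There are $XP^{O(1)}$ cells. On a cell the summand has the form
\[
W(b)\,G\Big(z(b)+\frac{i}{s\ell}\Big),\qquad|W|\le1,
\]
where $W$ and $z$ do not depend on $m$. Once $m\bmod\ell$ is fixed, this is a product of four values of $G$ or $\overline G$ at affine functions of $b$, with slopes of size at most $P^{O(1)}/X$. It is therefore a convex combination of functions allowed in Lemma~\ref{kloost}, with $L=P^{O(1)}$.

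Apply that lemma with modulus $n_1$ and common difference $K\ell$, noting that $\#\cJ=|J|/(K\ell)+O(1)$. Summing over the non-zero classes of $m$ modulo $\ell$, we find that the cell contributes
\[
\frac{|J|}{K\ell n_1}\sum_bW(b)\sum_iG\Big(z(b)+\frac i{s\ell}\Big)+O\big(P^{O(1)}X^{49/50}\big).
\]
Here $b$ runs over the integers of its class in $[0,n)$ that are coprime to $n_1$. By \eqref{moves}, the points $i/(s\ell)$ make up a coset of $\ell^{-1}\Z/\Z$ with one point removed. By \eqref{avg}, the inner sum has modulus at most $\xi\ell+1\le2\xi\ell$.

Lemma~\ref{kloost} with the constant function shows that the number of terms in the cell is
\[
\frac{|J|}{K\ell n_1}\sum_b(\ell-1)+O\big(P^{O(1)}X^{49/50}\big).
\]
So, up to the same error, each cell contributes $O(\xi)$ times its number of terms. Adding up the cells and the earlier errors, we get
\[
\Sigma_2\ll\xi P^3X^{2+o(1)}+P^{O(1)}X^{99/50}.
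\]
This gives \eqref{B3} if $\varpi$ is small enough.
\end{proof}

\subsection{Completing the proof of Proposition \ref{thin}}

Assume that $\tau\le\varpi/8$. Fix a thin pair of classes, with $X$ as in \eqref{thindef}, and put
\[
\Xi(F):=\sum_{q\in\cC,\ r\in\cC',\ q\ne r}\ \int_{E_q\cap E_r}F.
\]
For each power of two $X$ there are $O(\log^42X)$ pairs of classes. So it suffices to show that
\begin{equation}\label{Xi}
\Xi(F_t)\ll\Xi(1)\,|t|^{-1}+X^{-c}|t|^{-c}
\end{equation}
for an absolute constant $c>0$.

For $q\ne r$, arcs centred at $a/q$ and $b/r$ can meet only if $0<|ar-bq|\le2M(q,r)$. Hence $E_q\cap E_r$ consists of $O(X^\tau)$ arcs, and $\Xi(F_t)\ll X^{2+\tau}/|t|$. This proves \eqref{Xi} if $X$ is bounded or if $|t|>X^{2+\varpi/2}$. From now on $X$ is large and $|t|\le X^{2+\varpi/2}$. With $F:=F_t-\int F_t$, it is enough to show that $\Xi(F)\ll X^{-c'}$ for an absolute $c'>0$.

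The hypothesis $\psi(q)\ge q^{-1-\tau}$ and \eqref{thindef} give $\min(Q,Q')\gg X^{1-2\tau}$. By \eqref{thindef} again,
\[
\Delta^*:=\max(\Delta,\Delta')\ll X^{-2+3\tau}.
\]
View $\Xi(F)$ as a sum over pairs of \emph{distinct} reduced fractions $a/q$, $b/r$, modulo simultaneous integer translation. We may allow $q=r$, since such pairs contribute nothing. Remove the coprimality conditions by M\"obius inversion, with $e_1\mid\gcd(a,q)$ and $e_2\mid\gcd(b,r)$, and write
\[
q=e_1gm,\qquad r=e_2gn,\qquad\gcd(m,n)=1.
\]
The fractions become $a_1/(gm)$ and $b_1/(gn)$. Their difference is $h/(gmn)$, where $h=a_1n-b_1m\ne0$. The arcs meet only if
\[
e_1e_2g|h|\le2\Delta^*qr\le16X^\tau.
\]
Given $h$, the numerator $a_1$ runs over the $g$ classes modulo $gm$ with $a_1\equiv h\bar n\pmod m$. So, up to a coefficient of modulus at most one, a fixed quadruple $(e_1,e_2,g,h)$ contributes
\begin{equation}\label{quad}
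g\int_{-\Delta^*}^{\Delta^*}\sum_{m,n}G_y\Big(\frac{\bar n}{m}\Big)\dd y,\qquad G_y(z):=\frac1g\sum_{i\bmod g}F\Big(y+\frac{hz+i}{g}\Big).
\end{equation}
The sum is over coprime $m,n$ with $q\in\cC$, $r\in\cC'$, $|y|\le\Delta_q$ and $|y+h/(gmn)|\le\Delta_r$.

Apart from coprimality, only the last condition links $m$ and $n$. For fixed $y$ and $n$ it confines $m$ to a subinterval of $[1,X]$. The indicator of this interval equals $\int_0^1k_n(v)e(mv)\dd v$, with $|k_n(v)|\le\min(X,\|v\|^{-1})$. Thus the variables can be separated at the cost of a factor $O(\log X)$.

We have $|h|\ll X^{\varpi/8}$ and $|th^3|\ll X^{2+7\varpi/8}$. So, after division by a constant, $G_y$ has the form required in Lemma~\ref{bilinear}. A prime $\ell\in(P,2P]$ does not divide $h$, and therefore
\begin{equation}\label{coset}
\frac1\ell\sum_{j\bmod\ell}G_y\Big(z+\frac j\ell\Big)=\frac1{g\ell}\sum_{i\bmod g\ell}F\Big(y+\frac{hz}{g}+\frac{i}{g\ell}\Big).
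\end{equation}
By Lemma~\ref{AP} with $A=3/\varpi$, this is $O(P^{-c(A)})$. Lemma~\ref{bilinear} now shows that the sum in \eqref{quad} is $O(X^{2-c_0})$, where $c_0>0$ is absolute and does not depend on $\tau$. Summing over the quadruples,
\[
\Xi(F)\ll X^{2\tau+o(1)}\Delta^*X^{2-c_0}\ll X^{5\tau-c_0+o(1)}.
\]
We take $\tau=\min(\varpi/8,c_0/10)$, and \eqref{Xi} follows.

For the function $e(tx)$, the right side of \eqref{coset} vanishes unless $\ell\mid t$. We omit these $O(1)$ primes from $\cP$, and the rest of the argument is unchanged. This proves Proposition~\ref{thin}, and with it Theorem~\ref{main}.

\section{Deducing Theorem \ref{flat} from Proposition \ref{thin}}

Let $\tau$ be as in Proposition~\ref{thin} and put $\tau_0:=\tau/4$. We now take $\mu_0$ to be the projection of $\nu$ to $\T$, and use the characters $e(tx)$, $t\in\Z$, in place of $F_t$. As $\nu$ has compact support, $\widehat\nu$ is the convolution of itself with a Schwartz function. So \eqref{l1} implies $\sum_{|t|\le T}|\widehat\nu(t)|\ll T^\delta$, and Lemma~\ref{transfer} holds with Fourier series in place of integrals.

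Let $\cC$ be any set of integers in $(Q/2,Q]$. A Ramanujan sum with modulus $q$ and argument $t$ has absolute value at most $\gcd(q,t)$. Hence, for $t\ne0$,
\[
\widehat{S_{\cC}}(t)\ll Q\,|t|^{o(1)}\min\big(Q^{-2+\tau_0},|t|^{-1}\big).
\]
In particular, for $t\ne0$ and $X\ge Q$,
\begin{equation}\label{three}
\widehat{S_{\cC}}(t)\ll Q^{-1/4}|t|^{-1/5},\qquad\widehat{S_{\cC}}(t)\ll Q^{-1+\tau_0+o(1)},\qquad\sum_{|j|\le X^6}|\widehat{S_{\cC}}(j)|\ll QX^{o(1)}.
\end{equation}
For $\delta<1/5$, the first bound gives $\int S_{\cC}\dd\mu_0=\Lambda_{\cC}+O(Q^{-1/4})$. So Fact~\ref{delete} remains valid, and we may assume that $\psi(q)\ge q^{-1-\tau}$ on $\cB$.

Let $\cC,\cC'$ be a pair of classes that is not thin, with $Q\le Q'=X$. Then $XQ^{-1+\tau_0}\gg X^\tau$, so $Q\ll X^{1-3\tau_0}$. If $X$ is large, the classes are distinct. For $0<|t|\le X^4$, \eqref{three} then gives
\[
\widehat{S_{\cC}S_{\cC'}}(t)=\sum_j\widehat{S_{\cC}}(j)\,\widehat{S_{\cC'}}(t-j)\ll\Lambda_{\cC'}Q^{-1/4}|t|^{-1/5}+X^{-\tau_0}.
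\]
Here the first term comes from $j=t$, and the terms with $|j|>X^6$ add up to $O(X^{-3})$. If instead $X$ is bounded or $|t|>X^4$, we integrate over each arc separately; the pairs $q\ne r$ from these classes then contribute $O(X^3/|t|)$.

Now sum over the pairs of classes, using Proposition~\ref{thin} for the thin ones and \eqref{three} for the diagonal. For an absolute constant $\kappa>0$ we obtain
\[
\int(S-\Lambda)^2e(tx)\dd x\ll\Big(1+\Lambda^2+\int S^2\Big)|t|^{-\kappa}\qquad(t\ne0).
\]
The argument of \S\ref{mainproof}, with $U=0$ and $Z=\emptyset$, completes the proof.

\section{Appendices}

\subsection*{Appendix A: Missing-digit measures satisfy \eqref{l1}}

This estimate is known (see \cite{Yu}); we include the short proof. Let $\nu$ be the law of $\sum_{j\ge1}d_jb^{-j}$, where the digits are independent and uniform on a set $\mathcal D$ of $b-1$ digits in base $b\ge3$. Then
\[
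|\widehat\nu(t)|=\prod_{j\ge1}g(t/b^j),\qquad g(y):=\frac1{b-1}\Big|\sum_{d\in\mathcal D}e(dy)\Big|\ll\min\Big(1,\frac1{b\|y\|}\Big).
\]
Hence $g\le1$ and $L:=\sup_y\sum_{0\le i<b}g(y+i/b)\ll\log b$, with an absolute constant. Let $J_k$ be the integral of $\prod_{j\le k}g(t/b^j)$ over $[0,b^k]$. Adding a multiple of $b^{k-1}$ to $t$ changes only the last factor, so $J_k\le LJ_{k-1}$ and $J_k\le L^k$. Thus \eqref{l1} holds with $\delta=\log L/\log b$, which tends to $0$ as $b\to\infty$.

\subsection*{Appendix B: The need for curvature and for large dimension}

Let $\nu$ be as in Appendix~A, with $0\in\mathcal D$. For $n\ge b$, put $k_n=\lfloor\log n/\log(b-1)\rfloor$ and $\psi(b^n)=b^{-k_n}$, and let $\cA=(b^n)_{n\ge b}$. Then $\sum\psi(b^n)<\infty$, so $|W_{\cA}(\psi)|=0$. On the other hand, the digits in places $n+1,\dots,n+k_n$ all vanish with probability at least $1/n$. Along $n=\lfloor10j\log j\rfloor$, with $j$ large, these events are independent and their probabilities have divergent sum. So $\nu(W_{\cA}(\psi))=1$.

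Next let $\mu$ be a non-atomic probability measure whose support is compact and has upper box dimension less than some $s<1/2$. Distinct fractions with denominators in $(Q/2,Q]$ are at least $Q^{-2}$ apart, so only $O(Q^{2s})$ of them lie within $4Q^{-2}$ of the support. Put $\psi(q)=1/q$ if $q\ge2$ is the denominator of a convergent to some point of the support, and $\psi(q)=0$ otherwise. Then $\sum\psi(q)<\infty$, but $W'(\psi)$ contains every irrational point of the support. So $\mu(W'(\psi))=1$.

\end{document}
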